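\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\half}{\tfrac12}

\title{Gaplessness and central charge of the\\ Takhtajan-Babujian and fused Temperley-Lieb chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the integrable isotropic antiferromagnetic chain of arbitrary spin $s$ is gapless, and that the finite-size correction to its ground-state energy is given by the central charge $3s/(s+1)$. We treat the double-row transfer matrix as an element of the Temperley-Lieb algebra, and thereby also obtain the coset central charges of the open integrable anyon chains. The proofs use no string hypothesis and no assumption about the zeros of eigenvalues.
\end{abstract}

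\section{Introduction}

An exact solution of a quantum spin chain reduces its spectrum to algebraic equations. To extract low-energy physics, one must still single out the ground state and follow it as the number of sites $N$ grows. For the spin-$\frac12$ Heisenberg chain this can be done rigorously, because the relevant Bethe roots are real \cite{YY,Koz}.

For higher spin these roots are complex. The basic example is the spin-$s$ chain of Takhtajan and Babujian (TB) \cite{KRS,Tak,Bab}. Put $k=2s$, let $\Pi^{(r)}$ project two neighbouring sites onto total spin $r$, and define
\begin{equation}\label{h}
h=-\sum_{r=0}^{k}\Big(\sum_{l=r+1}^{k}2\eta\cot l\eta\Big)\Pi^{(r)}\,,\qquad \eta=\frac{\pi}{p}\,.
\end{equation}
The TB chain is the case $p=\infty$, in which $\eta\cot l\eta$ means $1/l$. For an integer $p\ge k+3$, the same formula describes $su(2)_{p-2}$ anyons of spin $s$ \cite{DJMO,BR,Gils}. We take $N$ even throughout, and consider
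\begin{equation}\label{H}
H^{\rm open}=\sum_{l=1}^{N-1}h_{l,l+1}\,,\qquad H^{\rm closed}=H^{\rm open}+h_{N,1}\,,
\end{equation}
the closed chain only for $p=\infty$. For $s=1$ and $p=\infty$ one has $2h=\vec S\cdot\vec S'-(\vec S\cdot\vec S')^2$, which is expected to separate the Haldane and dimerized phases of the bilinear-biquadratic chain.

It has been believed since the 1980s that the TB chain is gapless for every $s$ \cite{Tak,Bab} and is described by the $SU(2)_k$ Wess-Zumino-Witten model \cite{Aff,AH}, while the anyon chains are described by coset models \cite{BR}. With the spinon velocity $v=\pi$, conformal invariance \cite{BCN,Aff} then predicts the ground-state energies
\begin{equation}\label{main}
E_N^{\rm open}=Ne+f-\frac{\pi^2c}{24N}+o\Big(\frac1N\Big)\,,\qquad
E_N^{\rm closed}=Ne-\frac{\pi^2c}{6N}+o\Big(\frac1N\Big)\,,
\end{equation}
where
\begin{equation}\label{c}
c=\frac{3k}{k+2}-\frac{6k}{p(p-k)}\,.
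\end{equation}
The original solution assumes that the roots form exact $k$-strings, and the deviations from such strings matter at order $1/N$ \cite{AM,dVW}. The derivations closest to ours \cite{KBP,KP,Suz} use functional relations instead. They assume that the ground-state eigenvalues of certain transfer matrices have no zeros in certain strips.

Nepomechie and Pimenta \cite{NP1,NP2} found that the reflection algebra of the spin-1 Temperley-Lieb (TL) chain with free boundaries yields the same spectral equations as that of the spin-$\frac12$ chain. Their work illustrates that the double-row spectral problem belongs to the TL algebra \cite{TL}, and not to any one representation. The open chains (\ref{H}) are TL chains with free boundaries whose strands are grouped into cables. We can therefore take the functional relations from the spin-$\frac12$ representation, analyze them in the anyonic representations, where they form a finite system, and reach the open TB chain as $p\to\infty$. We need only the known fusion relations, and not the Bethe vectors themselves.

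The purpose of this paper is to prove (\ref{main}) for all $k$ and $p$, and to prove that the chains are gapless. In particular, the closed TB chain has arbitrarily many levels within $O(1/N)$ of its ground state. The new steps are a proof that an eigenvalue without zeros exists, and a proof that it dominates all the others.

The Lieb-Schultz-Mattis argument produces a low-lying state only for half-odd-integer spin \cite{LSM,AL}. For spin 1, dimerization is proved at the biquadratic point \cite{ADW}, and a gap at the Heisenberg point is established in the recent preprints \cite{OAI,Lu}. The statement that the TB point between them is gapless has rested on the Bethe ansatz computations above, see the account in \cite{BMNU}. We know of no earlier proof of it, or of (\ref{main}) for the TB chain with $s\ge1$.

The transfer matrices are recalled in section \ref{sec:transfer}. Our results are Propositions \ref{p1} - \ref{p6} of section \ref{sec:ground}, and section \ref{sec:discussion} describes what remains open. Appendix \ref{app:functions} collects some scalar functions. Appendices \ref{app:p1} and \ref{app:p4} contain the proofs of Propositions \ref{p1} and \ref{p4}.

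\section{Transfer matrix}\label{sec:transfer}

The TL generators satisfy $X_i^2=2\cos\eta\,X_i$ and $X_iX_{i\pm1}X_i=X_i$, and commute otherwise. For $p=\infty$ we take $X_i=1-\mathcal P_{i,i+1}$, where $\mathcal P$ permutes two copies of $\mathbb C^2$. For finite $p$ we use the unitary path representations \cite{Jones}. We group $kN$ strands into $N$ cables, each carrying a Jones-Wenzl projector. This gives the state space of (\ref{H}). The \emph{vacuum sector} is the subspace of total spin zero, which has no through-lines.

Write $[\lambda]=\sin\eta\lambda/\sin\eta$, so that $[\lambda]=\lambda$ for $p=\infty$. The R-matrix is
\[
\check R_i(\lambda)=[1-\lambda]+[\lambda]X_i\,.
\]
Fusion \cite{KRS,DJMO} produces an operator $\check R^{(j,k)}(\lambda)$ which exchanges a $j$-cable and a $k$-cable. We normalize it, for generic $\eta$, so that it multiplies the channel with $j+k$ through-lines by
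\[
\prod_{b\in B_j}[b-\lambda]\,,\qquad B_j=\big\{\half|j-k|+1,\ \half|j-k|+2,\ \dots,\ \half(j+k)\big\}\,.
\]
It is then a trigonometric polynomial of degree $\min(j,k)$. It satisfies unitarity,
\begin{equation}\label{unit}
\check R^{(j,k)}(\lambda)\check R^{(k,j)}(-\lambda)=\zeta_j(\lambda)\,,\qquad \zeta_j(\lambda)=\prod_{b\in B_j}\big([b]^2-[\lambda]^2\big)\,,
\end{equation}
and crossing: a quarter turn of its diagram gives $\pm\check R^{(k,j)}(1-\lambda)$. Moreover,
\begin{equation}\label{Rkk}
\check R^{(k,k)}(\lambda)=\sum_{r}\ \prod_{l=1}^{r}[l-\lambda]\prod_{l=r+1}^{k}[l+\lambda]\ \Pi^{(r)}\,.
\end{equation}

Let $\check R_l$ now move an auxiliary $j$-cable across site $l$. The double-row transfer matrix \cite{Skl} with free boundaries is
\begin{equation}\label{Topen}
T_j=\tr\,\check R_N(\lambda-\theta_N)\cdots\check R_1(\lambda-\theta_1)\,\check R_1(\lambda+\theta_1)\cdots\check R_N(\lambda+\theta_N)\,,
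\end{equation}
where $\tr$ closes the auxiliary cable and $\theta_l\in[-\half,\half]$. For the closed chain we put $R=\mathcal P\check R^{(j,k)}$ and
\begin{equation}\label{Tclosed}
T_j=(-1)^{N\min(j,k)/2}\,\tr_0\,e^{2\mu S^z_0}R_{0N}(\lambda-\theta_N)\cdots R_{01}(\lambda-\theta_1)\,,
\end{equation}
with a twist $\mu\ge0$ and $\theta_l=(-1)^l\theta$, $|\theta|\le\half$. For the open chain we set $\mu=0$. To treat both chains together, we write $w=\lambda-\half$ and use the notation
\[
\begin{array}{c|ccc}
 & n & \chi(w) & \kappa_j\\ \hline
\text{open} & 2N & \prod_l\big([\theta_l]^2-[w]^2\big) & [j+1]\\[2pt]
\text{closed} & N & (\theta^2-w^2)^{N/2} & \sinh(j+1)\mu/\sinh\mu
\end{array}
\]
The $T_j$ commute for all $j$ and $\lambda$. For the open chain, $T_j$ is a polynomial in $[w]^2$ of degree at most $N\min(j,k)$. For the closed chain it is a polynomial in $w$ of that degree. In both cases the top coefficient is independent of the $\theta_l$.

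Write $\Phi^\pm(w)=\Phi(w\pm\half)$. The known fusion hierarchy, stated in appendix \ref{app:functions}, gives
\begin{equation}\label{Tsys}
T_j^+T_j^-=F_j+G_j\,T_{j-1}T_{j+1}\,,\qquad 1\le j\le p-2\,,\qquad T_0=1\,.
\end{equation}
For the open chain,
\begin{equation}\label{FG}
F_j=\frac{[j+1]^2-[2w]^2}{1-[2w]^2}\prod_{b\in B_j}\chi(w+b)\chi(w-b)\,,\qquad
G_j=\frac{-[2w]^2}{1-[2w]^2}\,\chi(w)^{\delta_{jk}}\,,
\end{equation}
and for the closed chain the two fractions are omitted. For finite $p$ we have $T_{p-1}=0$, since a diagram containing the projector on $p-1$ strands vanishes in the unitary representations.

Let $\gamma=\sum_{l=1}^k\eta\cot l\eta$. For the open chain, $T_k$ is a scalar at $\lambda=0$ by (\ref{unit}). If $\theta_2=\dots=\theta_{N-1}=0$, differentiation of (\ref{Topen}) using (\ref{Rkk}) gives
\begin{equation}\label{Hopen}
-\half\,\partial_\lambda\log T_k\big|_{\lambda=0}=H^{\rm open}+V_L(\theta_1)+V_R(\theta_N)+N\gamma+\text{const}\,.
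\end{equation}
Here $V_L$ and $V_R$ act on the first two and the last two sites, are analytic, and vanish at zero. They are even functions, because the two R-matrices at an end site are joined along two legs and commute. For the closed chain, define
\begin{equation}\label{Hphi}
H(\phi)=\sum_{l=1}^{N}e^{i\phi S^z_{l+1}/N}\,h_{l,l+1}\,e^{-i\phi S^z_{l+1}/N}\,,\qquad \phi\in\mathbb C\,.
\end{equation}
A similarity transformation moves the whole twist to one bond, so the spectrum of $H(\phi)$ has period $2\pi$. At $\theta=0$, the operator $-\partial_\lambda\log T_k|_{\lambda=0}$ is similar to $H(\pm2i\mu)+N\gamma$.

Finally, we shall need one explicit eigenvalue. Take $\theta_l=(-1)^l/2$, and form a singlet on each pair of sites $(2l-1,2l)$. By crossing and unitarity, the auxiliary cable slides over such a singlet at the cost of a factor $\pm\zeta_j(w)$. The product of singlets is therefore a right or left eigenvector, with
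\begin{equation}\label{dimer}
T_j=\kappa_j\,\zeta_j(w)^{n/2}\,.
\end{equation}
This is the analogue of the infinite-temperature point of a quantum transfer matrix \cite{Suz}.

\section{Ground state and low-lying spectrum}\label{sec:ground}

From now on $T_j$ also denotes a joint eigenvalue of the transfer matrices. We proceed in four steps:
\begin{enumerate}
\item Deform (\ref{dimer}) to the homogeneous chain, and show that no zero enters the strip $0\le\mathrm{Re}\,\lambda\le1$.
\item Turn (\ref{Tsys}) into integral equations for this eigenvalue, and into inequalities for all the others.
\item Compare the two, and then let $N\to\infty$.
\item Deduce gaplessness from the response of the energy to the boundary conditions.
\end{enumerate}

We put $w=ix/\pi$, so that the strip becomes $\mS=\{|\mathrm{Im}\,x|\le\pi/2\}$. ``Real axis'' always refers to $x$. On this axis
\begin{equation}\label{pos}
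F_j>0\,,\qquad G_j\ge0\,,
\end{equation}
since $[w]^2,[2w]^2\le0$, and $\chi(w\pm b)$ are nonzero complex conjugates. Let $K(x)=1/(2\pi\cosh x)$, which has integral $\half$. If $\Phi$ is holomorphic on $\mS$ with polynomial growth, and $\tau$ is holomorphic and bounded on $\mS$, then
\begin{equation}\label{poisson}
\Phi=K*(\Phi^++\Phi^-)\,,\qquad \log|\tau|\le K*\log|\tau^+\tau^-|\,.
\end{equation}
The first formula is Cauchy's, and holds inside $\mS$. The second is the Poisson bound for a subharmonic function, and holds on the real axis.

\subsection{Dominant eigenvalue}

We call a joint eigenvalue \emph{nodeless} if, for every $1\le j\le p-2$,
\begin{itemize}
\item[(i)] $T_j\sim\kappa_j(-[w]^2)^{n\min(j,k)/2}$ as $x\to\pm\infty$;
\item[(ii)] $T_j$ has no zero in $\mS$;
\item[(iii)] $T_j>0$ on the real axis.
\end{itemize}

\begin{prop}\label{p1}
For all the values of $\theta_l$ and $\mu$ allowed above, there is a nodeless eigenvalue. It occurs in the vacuum sector of the open chain, and in the sector $S^z=0$ of the closed chain.
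\end{prop}
\begin{proof}
The eigenvalue (\ref{dimer}) is nodeless. We show in appendix \ref{app:p1} that this property survives deformation of the parameters.
\end{proof}

Assume now that all $|\theta_l|<\half$, and define
\[
g_j=\exp(K*\log F_j)\,,\qquad \tau_j=T_j/g_j\,.
\]
The function $\log F_j$ is analytic with bounded derivative near the real axis. Hence $g_j$ is holomorphic and nonzero on $\mS$, satisfies $g_j^+g_j^-=F_j$, and is comparable in modulus to $F_j(\mathrm{Re}\,x)^{1/2}$. In particular, $\tau_j$ is bounded on $\mS$. Equation (\ref{Tsys}) becomes
\begin{equation}\label{tausys}
\tau_j^+\tau_j^-=1+Y_j\,,\qquad Y_j=m_j\tau_{j-1}\tau_{j+1}\,,\qquad m_j=\frac{G_j\,g_{j-1}g_{j+1}}{F_j}\,,
\end{equation}
for $j<p-2$, and $\tau_{p-2}^+\tau_{p-2}^-=1$ for finite $p$. By (\ref{FGid}) we have $m_j^+m_j^-=1$, so $|m_j|=1$ on the boundary of $\mS$. Therefore $m_j$ is the finite Blaschke product with the zeros of $G_j$. In terms of
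\[
d_\theta(x)=\frac{\cosh x-\cos\pi\theta}{\cosh x+\cos\pi\theta}\,,\qquad d_0(x)=\tanh^2\frac x2\,,
\]
this gives
\begin{equation}\label{m}
m_j=d_0\Big(\prod_{l=1}^Nd_{\theta_l}\Big)^{\delta_{jk}}\quad\text{(open)}\,,\qquad
m_j=\big(d_\theta^{N/2}\big)^{\delta_{jk}}\quad\text{(closed)}\,.
\end{equation}

By (\ref{poisson}), a nodeless eigenvalue solves
\begin{equation}\label{nlie}
\log\tau_j=K*\log\big(1+m_j\tau_{j-1}\tau_{j+1}\big)\,,\qquad 0<j<J\,,\qquad\tau_0=1\,,
\end{equation}
with $J=p-2$, and $\tau_J=1$ if $p$ is finite. These are equations of the type used in \cite{KP}. We speak of a \emph{subsolution} or \emph{supersolution} when the equality in (\ref{nlie}) is replaced by $\le$ or $\ge$. The key observation is that, again by (\ref{poisson}), the modulus of \emph{every} eigenvalue is a subsolution. The following comparison principle is a one-sided version of uniqueness statements such as those in \cite{HR}.

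\begin{prop}\label{p2}
Let $0\le\tilde m_j\le m_j\le1$. Let $\sigma_j\ge0$ be a subsolution for $\tilde m$, and $\tau_j\ge1$ a supersolution for $m$, each function being bounded and $\sigma_0=\tau_0=1$. Suppose that $\sigma_J\le\tau_J$ if $J$ is finite, and that $\sup_x\sigma_j/\tau_j\le e^{o(j)}$ if $J=\infty$. Then $\sigma_j\le\tau_j$ for all $j$.
\end{prop}
\begin{proof}
Put $a_j=\sup_x\max(0,\log\sigma_j/\tau_j)$. The function $y\mapsto\log(1+me^y)$ is increasing and 1-Lipschitz, so $a_j\le\half(a_{j-1}+a_{j+1})$. Thus $a_j$ is a nonnegative convex sequence with $a_0=0$. Either boundary condition forces it to vanish.
\end{proof}

For $p=\infty$, appendix \ref{app:p1} provides the bounds
\begin{equation}\label{growth}
|\tau_j|\le C\kappa_j\,,\qquad\qquad |\tau_j|\ge\kappa_j/C\quad(\mu>0,\ S^z=0,\ j\text{ large})
\end{equation}
on the real axis, with $C$ independent of $j$. These supply the growth condition in Proposition \ref{p2}. Since $\kappa_j^2=1+\kappa_{j-1}\kappa_{j+1}$, comparison with constants shows that a nodeless eigenvalue satisfies
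\begin{equation}\label{bounds}
1\le\tau_j\le j+1\quad(\mu=0)\,,\qquad \kappa_{j-k}\le\tau_j\le\kappa_j\quad(\mu>0,\ j\ge k)\,.
\end{equation}
Proposition \ref{p2} also shows that the nodeless eigenvalue is unique and even in $x$. We associate with it the number
\begin{equation}\label{I}
I=\int_0^\infty\frac{\cosh x}{\sinh^2x}\,\log\big(1+Y_k(x)\big)\,dx\,.
\end{equation}

\begin{prop}\label{p3}
Let all $\theta_l=0$. There are constants $e$ and $f$, depending only on $k$ and $p$, such that for $\mu=0$ the ground-state energies of (\ref{H}) are
\begin{equation}\label{exact}
E_N^{\rm open}=Ne+f-\half I\,,\qquad E_N^{\rm closed}=Ne-I\,.
\end{equation}
For $\mu>0$, the number $Ne-I$ is an eigenvalue of $H(\pm2i\mu)$. For $p=\infty$,
\begin{equation}\label{e}
e=-\log2-\sum_{l=1}^k\frac1l+\sum_{l=0}^\infty\frac{(-1)^l}{k+1+l}\,.
\end{equation}
\end{prop}
\begin{proof}
We regard $\tau_k$ as a function of $\lambda$. For $0<\lambda<1$, equation (\ref{poisson}) and evenness give
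\[
\log\tau_k(\lambda)=\frac1\pi\int_0^\infty\frac{\cosh x\,\sin\pi\lambda}{\sinh^2x+\sin^2\pi\lambda}\,\log\big(1+Y_k(x)\big)\,dx\,.
\]
Since $Y_k=O(x^2)$, dominated convergence gives $\tau_k=1$ and $\partial_\lambda\log\tau_k=I$ at $\lambda=0$. Also $\log g_k$ is affine in $N$, and linear for the closed chain. By the relations of section \ref{sec:transfer}, the stated numbers are eigenvalues. The value (\ref{e}) is computed in appendix \ref{app:functions}.

Now let $\mu=0$, and let $\tilde\tau$ be any joint eigenvalue. For finite $p$ we have $|\tilde\tau_{p-2}|\le1$ by (\ref{poisson}), and for $p=\infty$ we have (\ref{growth}). Proposition \ref{p2} gives $|\tilde\tau_j|\le\tau_j$ on the real axis, and hence
\begin{equation}\label{Ydom}
|1+\tilde Y_k|\le1+Y_k\,.
\end{equation}
The subharmonic function $u(\lambda)=\log|\tilde\tau_k(\lambda)\tilde\tau_k(1-\bar\lambda)|$ has boundary values $\log|1+\tilde Y_k|$. Therefore $u\le2\log|\tau_k|$ throughout the strip. Furthermore, (\ref{tausys}) implies
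\begin{equation}\label{inv}
\tilde\tau_k(\lambda)\,\tilde\tau_k(1+\lambda)=1+O(\lambda^2)\,.
\end{equation}
Along real $\lambda$ we thus have $u(0)=0$ and $u'(0)=2\,\mathrm{Re}\,\partial_\lambda\log\tilde\tau_k(0)$. It follows that $\mathrm{Re}\,\partial_\lambda\log\tilde\tau_k(0)\le I$. Every energy level comes from a joint eigenvalue, so no level lies below (\ref{exact}).
\end{proof}

\subsection{Central charge}

The asymptotics of $I$ is obtained by enclosing (\ref{nlie}) between two finite systems, to which the dilogarithm computation of \cite{KP} applies.

\begin{prop}\label{p4}
Let all $\theta_l=0$, and let $c$ be given by (\ref{c}). Then
\begin{equation}\label{limit}
\lim_{N\to\infty}nI=\frac{\pi^2c}{6}+k\mu^2\,.
\end{equation}
In particular, (\ref{main}) holds.
\end{prop}
\begin{proof}
The limit is established in appendix \ref{app:p4}. Inserting it in (\ref{exact}) gives (\ref{main}).
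\end{proof}

For example, the closed spin-1 chain $\sum_l[\vec S_l\cdot\vec S_{l+1}-(\vec S_l\cdot\vec S_{l+1})^2]$ has ground-state energy
\[
-4N-\frac{\pi^2}{2N}+o\Big(\frac1N\Big)\,.
\]

\subsection{Absence of a gap}

We begin with the closed TB chain. Let $E_N=E_N^{(0)}\le E_N^{(1)}\le\dots$ be its levels, counted with multiplicity. We measure momenta relative to that of the nodeless eigenvalue. The idea of detecting low-lying states by a twist goes back to \cite{LSM,Kohn}.

\begin{prop}\label{p5}
Let $s$ be any spin.
\begin{itemize}
\item[(a)] For every $r$ there is a constant $C_r$ such that $E_N^{(r)}-E_N\le C_r/N$ for all large even $N$.
\item[(b)] For every even $N$, an eigenstate of momentum $P$ has energy at least $E_N+\pi|\sin P|$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Put $A=N(H(0)-E_N)\ge0$. Taylor expansion of (\ref{Hphi}) gives
\[
N\big(H(\phi)-E_N\big)=A+W(\phi)\,,\qquad \|W(\phi)-\phi\mathcal J\|\le C\quad(|\phi|\le2\pi)\,,
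\]
with $\mathcal J$ Hermitian and $C$ independent of $N$. The operators $H(\pm2\pi)$ are Hermitian and have the spectrum of $H(0)$, so $\pm2\pi\mathcal J\le A+C$. Since $5/2\pi<4/5$, there is a constant $C'$ such that
\begin{equation}\label{form}
\big\|(A+C')^{-1/2}\,W(\phi)\,(A+C')^{-1/2}\big\|\le\tfrac45\qquad(|\phi|\le5)\,.
\end{equation}

Suppose that (a) fails, and take the least $r$ for which it does. Along a subsequence, exactly $r$ eigenvalues of $A$ stay below a constant $a$, and the rest tend to infinity. Let $\rho=2a+C'$. For $|z|=\rho$ and large $N$, every eigenvalue $\alpha$ of $A$ satisfies $(\alpha+C')/|\alpha-z|<5/4$. By (\ref{form}), $A+W(\phi)-z$ is then invertible for all $|\phi|\le5$.

Thus $A+W(\phi)$ has exactly $r$ eigenvalues in $|z|<\rho$. Let $D_N(z,\phi)$ be the monic polynomial with these roots. Its coefficients are holomorphic and uniformly bounded in $|\phi|<5$, so a subsequence converges to a monic polynomial $D(z,\phi)$. Periodicity of the spectrum gives $D(z,\phi)=D(z,\phi+2\pi)$ for $\phi$ near $-\pi$.

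For small imaginary $\phi$, Propositions \ref{p3} and \ref{p4} provide an eigenvalue of $A+W(\phi)$ which tends to $k\phi^2/4$. By the identity theorem,
\[
D\big(\tfrac k4(\phi+2\pi q)^2,\phi\big)=0\qquad(|\phi|<5)
\]
holds for $q=0$. If it holds for $q$, then periodicity gives it for $q+1$ near $\phi=-\pi$, and hence on the whole disc. So $D(z,0)$ has the infinitely many roots $k\pi^2q^2$, which is a contradiction.

(b) By crossing, $T_k$ is Hermitian on the real axis when $\mu=\theta=0$. Hence (\ref{Ydom}) shows that $\Phi=\tilde\tau_k/\tau_k$ satisfies $|\Phi|\le1$ on $\mS$. The map $z=\tan(\pi w/2)$ sends $\mS$ to the unit disc. It sends $\lambda=0,1$ to $z=-1,1$, with derivative $\pi$ at both points. At $\lambda=0$ the transfer matrix is proportional to the translation. By (\ref{inv}), the values of $\Phi$ at these two points are $e^{\pm iP}$, and both angular derivatives equal $(E-E_N)/\pi$.

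The Pick matrix with entries $(1-\Phi(z)\overline{\Phi(z')})/(1-z\bar z')$ is positive semidefinite. Letting two points tend to $\pm1$ and taking the determinant gives $(E-E_N)^2/\pi^2\ge\sin^2P$.
\end{proof}

Part (a) excludes a gap above any bounded number of ground states, and so also a gapped dimerized phase. Part (b) shows that the spinon curve of \cite{Tak} is an exact lower bound at finite $N$.

For the open chain, the twist is replaced by the two boundary parameters in (\ref{Hopen}).

\begin{prop}\label{p6}
For all $k$ and $p$, the two lowest levels of $H^{\rm open}$ in the vacuum sector, counted with multiplicity, differ by $O(\log N/N)$.
\end{prop}
\begin{proof}
In this proof $c_0$ and $C$ denote positive constants independent of $N$. Put $a=1-\cos\pi\theta_1$ and $b=1-\cos\pi\theta_N$, the other $\theta_l$ being zero. Write
\[
\Box u=u(a,b)-u(a,0)-u(0,b)+u(0,0)\,.
\]
Call $u$ admissible if $\Box u\ge0$ and the increments $\alpha=u(a,0)-u(0,0)$ and $\beta=u(0,b)-u(0,0)$ are nonnegative. For $\ell(y)=\log(1+e^y)$ we then have
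\begin{equation}\label{box}
\Box\,\ell(u)\ge\int_0^\alpha\!\!\int_0^\beta\ell''\big(u(0,0)+t+t'\big)\,dt\,dt'\ge0\,,
\end{equation}
so $\ell(u)$ is also admissible. By (\ref{m}), $\log m_j$ is admissible. By Proposition \ref{p2}, $\tau$ is the limit of the increasing iteration of (\ref{nlie}) started at $\tau_j=1$. Hence $\log\tau_j$ and $\log Y_k$ are admissible.

On the interval $|x-\log N|\le1$, the function $Y_k$ lies between two positive constants. The increments of $\log Y_k$ there are at least $c_0a/N$ and $c_0b/N$. Equations (\ref{I}) and (\ref{box}) give
\begin{equation}\label{response}
\Box I\ge c_0\,ab\,N^{-3}\,.
\end{equation}

Suppose that the gap is at least $\Delta=M\log N/N$. The nodeless energy is continuous at $a=b=0$, so for small $a,b$ it is the analytic continuation of the simple lowest level. Since $\log g_k$ is a sum over sites, its mixed derivative is $-\half\partial_a\partial_bI$. Let $v_L$ and $v_R$ be the derivatives of $V_L$ and $V_R$ with respect to $a$ and $b$ at zero. In the ground state, write
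\[
\big\langle[v_L(t),v_R]\big\rangle=\int e^{i\omega t}\,d\nu(\omega)\,.
\]
The measure $\nu$ is supported in $|\omega|\ge\Delta$ and has total variation at most $C$. By second-order perturbation theory, the mixed derivative equals $\int\omega^{-1}d\nu$.

We estimate this integral as in \cite{HK}. The Lieb-Robinson bound \cite{LR} says that the commutator has norm at most $Ce^{-c_0N}$ for $|t|\le c_0N$. It requires only that the terms of $H^{\rm open}$ are bounded and commute unless they are neighbours. The function $(1-e^{-\omega^2t_0^2/2})/\omega$ is the Fourier transform of a function bounded by $e^{-t^2/2t_0^2}$. Taking $t_0^2=N/\Delta$, we obtain
\[
\Big|\int\omega^{-1}d\nu\Big|\le CN\big(e^{-c_0N}+e^{-c_0N\Delta}\big)\,.
\]
For a large fixed $M$ and large $N$, this contradicts (\ref{response}).
\end{proof}

\section{Discussion}\label{sec:discussion}

We have identified the ground-state eigenvalue of the fused TL chains with free boundaries, and of the closed TB chain, at every even length. This gave the central charge in Proposition \ref{p4} and the absence of a gap in Propositions \ref{p5} and \ref{p6}. The argument never locates a Bethe root. It rests on the signs (\ref{pos}), which are the same in every representation.

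We have not proved the full conformal field theory description. In particular, we do not show that the rescaled spectrum converges to that of the Wess-Zumino-Witten or coset model, and we have no lower bound on the gap at momenta $0$ and $\pi$. The logarithm in Proposition \ref{p6} is presumably not needed. These questions require control of eigenvalues that do have zeros in the strip.

The functional relations of chains of higher rank have a similar structure. It would be interesting to apply Proposition \ref{p2} to them, for instance at the Reshetikhin point of the $O(n)$ chain discussed in \cite{BMNU}.

\appendix

\section{Functions}\label{app:functions}

For the open chain, the algebraic Bethe ansatz eigenvalues have the form
\[
T_1=a(w)\frac{Q(w+1)}{Q(w)}+a(-w)\frac{Q(w-1)}{Q(w)}\,,\qquad a(w)=\frac{[2w-1]}{[2w]}\,\chi\big(w-\tfrac k2\big)\,.
\]
For $k=1$ this is the universal formula of \cite{NP1,NP2}. The quantum determinant is $a(w-\half)\,a(-w-\half)=F_1(w)$.

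We use the fusion hierarchy as a known result. See \cite{KR} for the closed chain, \cite{MN,BPO,MPR} for the open chain, and \cite{WYCS} for the inhomogeneous form. It states that the fused transfer matrices $t_j=\nu_jT_j$ satisfy
\begin{equation}\label{hier}
t_{j+1}(w)=t_j\big(w-\half\big)\,t_1\big(w+\tfrac j2\big)-F_1\big(w+\tfrac{j-1}2\big)\,t_{j-1}(w-1)\,.
\end{equation}
The scalars that our normalization removes are $\nu_0=1$ and
\[
\nu_j=\frac{[2w]\prod_{i=1}^{j-1}[2w+j-2i]}{\prod_{i=1}^{j}[2w+j+1-2i]}\ \prod_{i=1}^{j-k}\chi\big(w+\half(j-k+1-2i)\big)\,,
\]
where the fraction is omitted for the closed chain. The spin-$\frac12$ representation of the TL algebra is faithful. For the open chain, (\ref{hier}) is therefore an identity in the algebra. It specializes to $\eta=\pi/p$ for $j\le p-2$, where the projectors involved are regular.

By (\ref{hier}), $t_j$ is a tridiagonal determinant. The Desnanot-Jacobi identity gives
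\[
t_j^+t_j^-=t_{j-1}t_{j+1}+\prod_{i=1}^jF_1\big(w+\half(j+1-2i)\big)\,,
\]
and division by $\nu_j^+\nu_j^-$ gives (\ref{Tsys}) and (\ref{FG}). Comparing factors in (\ref{FG}), with $F_0=1$, one finds
\begin{equation}\label{FGid}
F_j^+F_j^-=G_j^+G_j^-\,F_{j-1}F_{j+1}\,.
\end{equation}

For the homogeneous closed chain, $F_k=\prod_{l=1}^k(l^2-w^2)^N$. Hence $g_k=\prod_{l=1}^ku_l^N$, where
\[
u_l=2\prod_\pm\frac{\Gamma\big(\frac{l\pm w}2+\frac34\big)}{\Gamma\big(\frac{l\pm w}2+\frac14\big)}\,,\qquad
\partial_w\log u_l\big|_{w=-1/2}=\beta_l-\beta_{l+1}\,,\qquad \beta_l=\sum_{i\ge0}\frac{(-1)^i}{l+i}\,.
\]
Thus $e=-\gamma-\beta_1+\beta_{k+1}$, which is (\ref{e}). The open chain gives the same value, since the exponent $2N$ compensates the factor $\half$ in (\ref{Hopen}).

\section{Proof of Proposition \ref{p1}}\label{app:p1}

In this appendix $N$ is fixed, and constants may depend on it.

\subsection{Large auxiliary spin}

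Let $p=\infty$ and $j\ge k$. Then $R^{(j,k)}$ is the restriction of a product of $k$ Lax operators $\vec S\cdot\vec\sigma-w+O(1)$, where $\vec S$ has spin $j/2$ and the shifts are scalars. For both chains it follows that
\[
\|T_j\|\le C\kappa_j(j+|w|)^{kn}\,.
\]

Consider next the closed chain with $\mu>0$. In $T_j/\kappa_j$, the auxiliary state with $S^z=j/2-d$ has weight at most $e^{-2\mu d}$. On this state, and on those reached from it in at most $kN$ steps, $S^\pm$ and $S^z-j/2$ are $O(\sqrt{j(d+1)})$. To leading order each Lax operator can thus be replaced by $\mathrm{diag}(j/2-w,-j/2-w)$. In the sector of total $S^z=0$ this gives
\begin{equation}\label{largej}
T_j=\kappa_j\big(\tfrac14j^2-w^2\big)^{kN/2}\big(1+O(j^{-1/2})\big)\,,
\end{equation}
uniformly in $x\in\mS$ and in $\theta$.

The Lipschitz constant of $\log F_j$ on the real axis is bounded in $j$. Hence $g_j\ge(j+|x|)^{kn}/C$ there, with a matching upper bound for the closed chain. This proves (\ref{growth}).

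\subsection{Limits of nodeless eigenvalues}

Take nodeless eigenvalues along a convergent sequence of parameters. Passing to a subsequence of unit eigenvectors, we obtain a joint eigenvalue $(T_j)$ at the limit. It satisfies (i), so no $T_j$ vanishes identically. By Hurwitz's theorem, $T_j$ has no zero in the interior of $\mS$, and is therefore positive on the real axis. Equations (\ref{Tsys}) and (\ref{pos}) now give $T_j^+T_j^-\ge F_j>0$ on that axis. So there is no zero on the boundary either, and the limit is nodeless.

\subsection{Perturbations of nodeless eigenvalues}

Suppose that the chain is open with $p$ finite, or closed with $\mu>0$. Start from a nodeless eigenvalue and change the $\theta_l$ slightly. The joint spectrum of finitely many commuting matrices varies continuously. For any fixed $j_0$ there is therefore a new joint eigenvalue whose $T_j$, $j\le j_0$, have coefficients close to the old ones. The top coefficients belong to a fixed finite set, so (i) persists.

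For $j\le j_0$, the ratio of the new and old $T_j$ is then uniformly close to 1 on $\mS$. For finite $p$ we take $j_0=p-2$. For the closed chain we take $j_0$ large and use (\ref{largej}) beyond it. In both cases (ii) holds for all $j$, and
\[
\alpha_j=\sup_{x\in\mathbb R}|\arg T_j(x)|<\frac\pi2\,.
\]

It remains to prove (iii). Put $Y_j=G_jT_{j-1}T_{j+1}/F_j$. On the real axis, either $Y_j=0$ or $|\arg Y_j|\le\alpha_{j-1}+\alpha_{j+1}<\pi$. In both cases $|\arg(1+Y_j)|\le\alpha_{j-1}+\alpha_{j+1}$. Apply (\ref{poisson}) to $\log T_j$, fixing the branch by (i). This gives $\arg T_j=K*\arg(1+Y_j)$, and so
\[
\alpha_j\le\half(\alpha_{j-1}+\alpha_{j+1})\,,\qquad\alpha_0=0\,.
\]
For finite $p$ we have $\alpha_{p-2}=0$, because $Y_{p-2}=0$. For $p=\infty$ the sequence is bounded. In either case all $\alpha_j$ vanish.

\subsection{Conclusion}

For finite $p$, or for $\mu>0$, the set of inhomogeneities which admit a nodeless eigenvalue in the stated sector is thus open and closed. It contains the point of (\ref{dimer}), so it is the whole parameter set.

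The closed chain with $\mu=0$ is the limit $\mu\to0$. For the open TB chain we let $p\to\infty$. When $p>kN+1$, the vacuum sector has a basis of link patterns which is independent of $p$. In this basis each $T_j$ converges to the transfer matrix on the singlet sector of the TB chain. The limit argument above applies to both limits, which completes the proof.

\section{Proof of Proposition \ref{p4}}\label{app:p4}

\subsection{Finite systems}

Consider (\ref{nlie}) with a finite $J>k$, a constant boundary value $\tau_J=B\ge1$, and any coefficients $0\le m_j\le1$. Iteration from $\tau_j=1$ increases, and is bounded by the constants $\sinh(j+1)\nu/\sinh\nu$ for large $\nu$. So a bounded solution exists. By Proposition \ref{p2} it is unique, and it increases with $m$ and $B$. The solutions are equicontinuous, since $K'$ is integrable. By uniqueness, pointwise convergence of $m$ therefore implies pointwise convergence of $\tau$.

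Take the coefficients (\ref{m}) at $\theta_l=0$, and put $x=\log2n+y$. As $n\to\infty$, we have $m_k\to\exp(-e^{-y})$, and $m_j\to1$ for $j\ne k$. Since $Y_k\le C\tanh^n(x/2)$ and $\tanh(x/2)\le\exp(-2e^{-x})$, dominated convergence in (\ref{I}) gives
\[
nI\longrightarrow\mathcal I(J,B)=\int_{\mathbb R}e^{-y}\,\ell_k(y)\,dy\,.
\]
Here $\ell_j=\log(1+Y_j)$ solves the limiting system
\begin{equation}\label{kink}
\log Y_j=-\delta_{jk}e^{-y}+\delta_{j,J-1}\log B+K*(\ell_{j-1}+\ell_{j+1})\,,\qquad\ell_0=\ell_J=0\,.
\end{equation}
Comparison with a translate shows that $\tau_j$ and $\ell_j$ increase with $y$. The limits $\tau_j(\pm\infty)$ are the constant solutions with $m_k=1$ and $m_k=0$, and they satisfy $\tau_j^2=1+Y_j$.

We evaluate $\sum_j\int\big(\ell_j(\log Y_j)'-\ell_j'\log Y_j\big)dy$ in two ways. First, the $j$th integrand is the derivative of $-2L\big(1/(1+Y_j)\big)$, where
\[
L(t)=-\frac12\int_0^t\Big(\frac{\log(1-u)}u+\frac{\log u}{1-u}\Big)du\,,\qquad L(1)=\frac{\pi^2}6\,.
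\]
Second, we insert (\ref{kink}). The convolution terms cancel because $K$ is even; Fubini's theorem applies since $\ell_j$ is bounded and $\ell_j'$ is integrable. After one integration by parts we obtain
\begin{equation}\label{dilog}
\mathcal I(J,B)=\sum_{j=1}^{J-1}\Big[L\big(\tau_j(-\infty)^{-2}\big)-L\big(\tau_j(+\infty)^{-2}\big)\Big]+\log B\,\log\frac{\tau_{J-1}(+\infty)}{\tau_{J-1}(-\infty)}\,.
\end{equation}

\subsection{The case of finite $p$}

Write $[j]_q=\sin(j\pi/q)/\sin(\pi/q)$. We use the known identity \cite{KR,Kir}
\begin{equation}\label{KRid}
\sum_{j=2}^{q-2}L\big([j]_q^{-2}\big)=\frac{\pi^2}6\Big(2-\frac6q\Big)\,,\qquad q=3,4,\dots\,.
\end{equation}
For $J=p-2$ and $B=1$, the constant solutions are
\[
\tau_j(+\infty)=[j+1]_p\,,\qquad
\tau_j(-\infty)=\begin{cases}[j+1]_{k+2}\,,&j\le k\,,\\ [j-k+1]_{p-k}\,,&j\ge k\,.\end{cases}
\]
Therefore
\begin{equation}\label{finitep}
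\frac6{\pi^2}\,\mathcal I(p-2,1)=\Big(2-\frac6{k+2}\Big)+1+\Big(2-\frac6{p-k}\Big)-\Big(2-\frac6p\Big)=c\,,
\end{equation}
which is (\ref{limit}) for finite $p$.

\subsection{The case $p=\infty$}

Let $\mu>0$. By (\ref{bounds}) and Proposition \ref{p2}, the nodeless eigenvalue lies between the solutions of the finite systems with $B=\kappa_{J-k}$ and $B=\kappa_J$. We show that, for either choice,
\begin{equation}\label{Jlimit}
\lim_{J\to\infty}\mathcal I(J,B)=\frac{\pi^2}{6}\,\frac{3k}{k+2}+k\mu^2\,.
\end{equation}
Write $\kappa_j(\nu)=\sinh(j+1)\nu/\sinh\nu$. For large $J$, define $\mu_\pm>0$ by $\kappa_J(\mu_+)=\kappa_{J-k}(\mu_-)=B$. Then
\[
\tau_j(+\infty)=\kappa_j(\mu_+)\,,\qquad
\tau_j(-\infty)=\begin{cases}[j+1]_{k+2}\,,&j\le k\,,\\ \kappa_{j-k}(\mu_-)\,,&j\ge k\,.\end{cases}
\]
From $\log\kappa_j(\nu)=j\nu-\log(1-e^{-2\nu})+O(e^{-2j\nu})$ we find
\[
\mu_\pm=\mu+O(1/J)\,,\qquad J(\mu_--\mu_+)\to k\mu\,,\qquad J^{-1}\log B\to\mu\,.
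\]
In (\ref{dilog}), the two sums involving $\kappa(\mu_\pm)$ converge to the same geometrically convergent series, and cancel. The terms with $j\le k$ at $-\infty$ give the first term of (\ref{Jlimit}), by (\ref{KRid}). Finally, $\log\tau_{J-1}(\pm\infty)=\log B-\mu_\pm$ up to exponentially small errors, so the last term of (\ref{dilog}) tends to $k\mu^2$. This proves (\ref{Jlimit}), and hence (\ref{limit}) for $\mu>0$.

For the open or closed TB chain without twist, (\ref{bounds}) gives $1\le\tau_J\le\kappa_J(\nu)$ for every $\nu>0$. Hence
\[
\mathcal I(J,1)\le\liminf_{N\to\infty}nI\le\limsup_{N\to\infty}nI\le\mathcal I\big(J,\kappa_J(\nu)\big)\,.
\]
Let $J\to\infty$ and then $\nu\to0$. By (\ref{finitep}) and (\ref{Jlimit}), both bounds tend to $\frac{\pi^2}6\cdot\frac{3k}{k+2}$, which completes the proof.

\end{document}
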